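\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{One cannot hear the degree of a $1/3$-H\"older circle map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any two integers $d_0,d_1$ we construct maps $f,g\in C^{0,1/3}(\T;\Sone)$ of degrees $d_0,d_1$ such that $|\wh f(n)|=|\wh g(n)|$ for every $n\in\Z$. The exponent $1/3$ is optimal. This answers Brezis's Open Problem 5.5 in the negative, for $C^{0,\alpha}$ with every $\alpha\le1/3$ and for $W^{1/p,p}$ with every $p>3$. Cieszy\'nski and Frank--Ivanisvili had shown that no linear summation process recovers the degree in these spaces. Our result shows that no procedure based on the Fourier moduli does. Only $O(\log R)$ Fourier coefficients of our two maps differ in $[-R,R]$, and this is optimal too.
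\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$. An integral without a domain denotes the mean over $\T$. We write
\[
\wh u(n)=\int u(x)e^{-inx},\qquad \spec u=\{n:\wh u(n)\ne0\},\qquad
[u]=\sup_{x\ne y\in\R}\frac{|u(x)-u(y)|}{|x-y|^{1/3}} .
\]
For smooth $f:\T\to\Sone$ one has $\deg f=\sum_n n|\wh f(n)|^2$. Brezis asked how much regularity is needed for the moduli $|\wh f(n)|$ to determine $\deg f$.

\subsection*{Previous results}

Kahane \cite{K} proved that
\[
\deg f=\lim_{h\downarrow0}\sum_n|\wh f(n)|^2\,\frac{\sin nh}{h}
\]
for $f\in C^{0,\alpha}$ with $\alpha>1/3$, and that this formula can fail in $C^{0,1/3}$. Brezis \cite{B06} extended the formula to $W^{1/3,3}$, and hence to $W^{1/p,p}$ for $1<p\le3$.

Bourgain and Kozma \cite{BK} constructed two continuous maps with the same Fourier moduli and different degrees. Their construction gives only a modulus of continuity of inverse tower type. They record the conjecture that the moduli determine the degree in every $W^{1/p,p}$. Open Problem 5.5 in Brezis's list \cite{B23} asks whether they do so in $W^{1/p,p}$ for $p>3$, or in $C^{0,\alpha}$ for $\alpha\le1/3$.

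Recent progress concerns linear recovery \cite[Open Problem 5.6]{B23}. A \emph{summation process} is a family $(\sigma_{n,\varepsilon})$ such that $\sup_n|n\sigma_{n,\varepsilon}|<\infty$ for each $\varepsilon$, and $\sigma_{n,\varepsilon}\to1$ as $\varepsilon\downarrow0$ for each $n$. Put
\[
\Sigma_\varepsilon(f)=\sum_n n\sigma_{n,\varepsilon}|\wh f(n)|^2 .
\]
Cieszy\'nski \cite{C} proved that, for $\alpha<1/3$ and any functionals $T_j(f)=\sum_nb^{(j)}_n|\wh f(n)|^2$ with $b^{(j)}\in\ell^\infty$,
\begin{equation}\label{eq:C}
\sup_{f\in C^{0,\alpha}(\T;\Sone)}\ \limsup_{j\to\infty}|T_j(f)-\deg f|=\infty .
\end{equation}
Frank and Ivanisvili \cite{FI} reached the endpoint: for every summation process there is $f\in C^{0,1/3}(\T;\Sone)$ with $\Sigma_\varepsilon(f)\not\to\deg f$. Both papers leave Problem 5.5 open, for every $0<\alpha\le1/3$ and every $p>3$.

\subsection*{New results}

\begin{theorem}\label{thm:main}
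For any distinct integers $d_0,d_1$ there are $f,g\in C^{0,1/3}(\T;\Sone)$ such that
\[
\deg f=d_0,\qquad \deg g=d_1,\qquad |\wh f(n)|=|\wh g(n)|\quad\text{for all }n\in\Z .
\]
Moreover $[f]^3+[g]^3\le C(|d_0|+|d_1|)$ with an absolute constant $C$, and
\[
\#\{n:|n|\le R,\ \wh f(n)\ne\wh g(n)\}=O(\log R)\qquad(R\to\infty).
\]
\end{theorem}

We deduce this from the case $d=1$, $t=0$ of a statement about a single map.

\begin{theorem}\label{thm:single}
Let $d\in\Z$ and $t\in\R$. There are a map $F\in C^{0,1/3}(\T;\Sone)$ of degree $d$ and an integer $n_0\ge1$ such that, for all $n\ge1$,
\begin{equation}\label{eq:single}
n\bigl(|\wh F(n)|^2-|\wh F(-n)|^2\bigr)=
\begin{cases}t,&n=n_0,\\ 0,&n\ne n_0.\end{cases}
\end{equation}
The spectrum of $\re F$ has $O(\log R)$ elements in $[-R,R]$. If $d$ is odd, one can also require $F(x+\pi)=-F(x)$.
\end{theorem}

\begin{corollary}\label{cor}\leavevmode
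\begin{enumerate}
\item[(a)] The Fourier moduli determine the degree in $C^{0,\alpha}(\T;\Sone)$ if and only if $\alpha>1/3$. They determine it in $W^{1/p,p}(\T;\Sone)$, $1<p<\infty$, if and only if $p\le3$.
\item[(b)] Let $\Omega$ be a modulus of continuity. The Fourier moduli determine the degree among maps with modulus of continuity $O(\Omega)$ if and only if $\liminf_{h\downarrow0}h^{-1/3}\Omega(h)=0$.
\item[(c)] Formula \eqref{eq:C} holds for all $\alpha\le1/3$ and for arbitrary complex-valued functions $T_j$ of the Fourier moduli. Neither linearity nor continuity is needed.
\item[(d)] There are two fixed maps of degree zero in $C^{0,1/3}(\T;\Sone)$ such that every summation process fails on at least one of them. Also, for any $d\in\Z$ and $t\in\R$ there is a map $F\in C^{0,1/3}(\T;\Sone)$ of degree $d$ with $\Sigma_\varepsilon(F)\to t$ for every summation process that is even in $n$.
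\end{enumerate}
\end{corollary}

Part (d) answers the question about degree zero in \cite[Remark 1.2(d)]{FI}. For even processes it also answers the question there about prescribing the limit.

The next proposition shows that the logarithmic bound in Theorem \ref{thm:main} has the optimal order. So does the bound on the seminorms when $d_0d_1\le0$.

\begin{proposition}\label{prop:opt}
Let $f,g\in C^{0,1/3}(\T;\Sone)$ have the same Fourier moduli and different degrees. Then $[f]^3+[g]^3\ge6|\deg f-\deg g|$, and
\[
\liminf_{R\to\infty}\frac{\#\{n:|n|\le R,\ \wh f(n)\ne\wh g(n)\}}{\log R}>0 .
\]
\end{proposition}

\subsection*{The method}
If $F=u+iv$ with $u,v$ real, then
\begin{equation}\label{eq:uv}
|\wh F(n)|^2-|\wh F(-n)|^2=4\im\bigl(\wh u(n)\ov{\wh v(n)}\bigr).
\end{equation}
This vanishes outside $\spec u$, whatever $v$ is. We therefore take $u$ with boundedly many frequencies in each dyadic block, and $v=\pm\sqrt{1-u^2}$. Only boundedly many equations per block remain. If $u$ has period $2\pi/M$, these equations see only the average of the sign $\pm$ over the $M$ periods. The degree $d$ then enters through the small parameter $d/M$, and the problem becomes perturbative.

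In each block, all equations but one are quadratic to leading order. The last is cubic, and is governed by the resonance $2^k+2^k=2^{k+1}$ between terms of amplitude $2^{-k/3}$. This use of a lacunary series is due to Kahane \cite{K}. Frank and Ivanisvili \cite[Proposition 3.1]{FI} used it to obtain an identity like \eqref{eq:single} for a signed average of maps of degree zero.

We solve the equations with the Poincar\'e--Miranda theorem \cite{M}: a continuous map $G:\prod_{i=1}^n[-r_i,r_i]\to\R^n$ has a zero if, for each $i$, $G_i\le0$ on the face $x_i=-r_i$ and $G_i\ge0$ on the face $x_i=r_i$.

\section{Reduction to a perturbative problem}

Throughout the construction,
\[
c(y)=\cos3y,\qquad s(y)=\sin3y,\qquad y_r=\frac{r\pi}3,\qquad I_r=(y_r,y_{r+1})\quad(r\in\Z).
\]
For $\delta\in\R$, let $\chi_\delta$ be the $\pi$-periodic function equal to $1,\delta,-1$ on $I_0,I_1,I_2$ respectively. For $|w|\le1/4$ put
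\[
\Gamma(y,w)=\sqrt{1-2c(y)w-s(y)^2w^2},
\]
with the principal square root. To a real continuous function $W$ on $\T$ with $\|W\|_\infty\le1/4$ we associate
\begin{equation}\label{eq:XY}
X=c+s^2W,\qquad Y=s\,\Gamma(\cdot,W),\qquad
E(n)=\im\Bigl(\wh X(n)\,\ov{\wh{\chi_\delta Y}(n)}\Bigr).
\end{equation}
Then $X^2+Y^2=1$, $X(y_r)=(-1)^r$ and $Y(y_r)=0$. The function $\Gamma$ is smooth and is positive for real $w$. In particular, $X,Y\in C^{0,1/3}$ if $W\in C^{0,1/3}$.

\begin{proposition}\label{prop:core}
There are $\delta_0>0$, an integer $N\geq1$ and a finite set $S\subset\Z$ with the following property. For all $\delta,\delta'\in[-\delta_0,\delta_0]$ there is a real $W\in C^{0,1/3}(\T)$, with $\|W\|_\infty\le1/4$ and $W(y+\pi)=-W(y)$, such that
\[
E(3)=\frac{\delta'}{12},\qquad E(n)=0\quad(n\ge1,\ n\ne3),
\]
and
\begin{equation}\label{eq:spec}
\spec X\subset\{\pm3\}\cup\{\pm(2^kN+j):k\ge0,\ j\in S\}.
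\end{equation}
\end{proposition}

We prove this in Sections \ref{sec:env}--\ref{sec:solve}. First we deduce the theorems from it.

\begin{proof}[Proof of Theorem \ref{thm:single}]
Choose $M>|d|$ with $M\equiv d\pmod2$, so large that Proposition \ref{prop:core} applies to $\delta=d/M$ and $\delta'=t/M$. Let $W,X,Y$ be the resulting functions.

Choose signs $\varsigma_l\in\{\pm1\}$, $l\in\Z/6M\Z$, as follows. Let $\varsigma_l=1$ if $l\equiv0\pmod3$, and $\varsigma_l=-1$ if $l\equiv2\pmod3$. On each of the two classes $l\equiv1$ and $l\equiv4\pmod6$, choose $M$ signs with sum $d$. If $d$ is odd, then $l\mapsto l+3M$ exchanges these two classes, and we arrange that $\varsigma_{l+3M}=\varsigma_l$. Let $\varsigma(x)=\varsigma_l$ when $y_l\le Mx<y_{l+1}$, and set
\[
F=u+iv,\qquad u(x)=X(Mx),\qquad v(x)=\varsigma(x)Y(Mx).
\]
Then $|F|=1$. The sign $\varsigma$ changes only at zeros of $Y(M\cdot)$. Hence $[v]\le2[Y(M\cdot)]$, and $F\in C^{0,1/3}$. Both $X$ and $Y$ change sign under translation by $\pi$, so $F(x+\pi)=-F(x)$ when $d$ is odd. The assertion about $\spec u$ follows from \eqref{eq:spec}.

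Replacing $W$ by $\vartheta W$, $0\le\vartheta\le1$, gives a homotopy of continuous circle-valued maps. At $\vartheta=0$ the map equals $e^{3iM\varsigma_lx}$ on $M^{-1}I_l$, and its argument changes by $\pi\varsigma_l$ on that interval. Therefore
\[
\deg F=\frac12\sum_{l=0}^{6M-1}\varsigma_l=d .
\]

We have $\wh u(n)=0$ unless $M\mid n$, and $\wh u(Mn)=\wh X(n)$. Translation by $2\pi/M$ shifts the index $l$ by $6$. Thus, almost everywhere,
\[
\frac1M\sum_{j=0}^{M-1}\varsigma\Bigl(x+\frac{2\pi j}M\Bigr)=\chi_\delta(Mx).
\]
Since $Y(Mx)e^{-iMnx}$ has period $2\pi/M$, it follows that $\wh v(Mn)=\wh{\chi_\delta Y}(n)$. So the quantity \eqref{eq:uv} vanishes off $M\Z$ and equals $4E(n)$ at $Mn$. This gives \eqref{eq:single} with $n_0=3M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $F$ from Theorem \ref{thm:single} with $d=1$, $t=0$ and $F(x+\pi)=-F(x)$. The formulas
\[
f_0(2x)=-e^{ix}\,\ov{F(x)},\qquad f_1(2x)=e^{ix}F(x)
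\]
define maps $f_0,f_1\in C^{0,1/3}(\T;\Sone)$ of degrees $0$ and $1$. Their coefficients satisfy
\[
\wh{f_0}(n)=-\ov{\wh F(1-2n)},\qquad \wh{f_1}(n)=\wh F(2n-1),\qquad
\wh{f_1}(n)-\wh{f_0}(n)=2\,\wh{\re F}(2n-1).
\]
So the moduli agree, and the coefficients differ for only $O(\log R)$ indices in $[-R,R]$. With $D=d_1-d_0$, take
\[
f(x)=e^{id_0x}f_0(Dx),\qquad g(x)=e^{id_0x}f_1(Dx).
\]
These maps have degrees $d_0,d_1$ and inherit both spectral properties. They satisfy $[f],[g]\le C(|d_0|^{1/3}+|D|^{1/3})$.
\end{proof}

\section{A nondegenerate envelope}\label{sec:env}

The function $W$ will be a lacunary series whose terms are modulated by trigonometric polynomials of bounded degree. In this section we choose these polynomials. Put
\[
\tau=\chi_0\,sc=\tfrac12\chi_0\sin6y,\qquad \omega_\delta=\chi_\delta\,s^3 .
\]
We claim that
\begin{equation}\label{eq:coeff}
\begin{aligned}
\wh\tau(n)&=\frac{9}{\pi(36-n^2)}&&\text{if }n\equiv\pm2\pmod 6,\\
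\wh{\omega_0}(n)&=\frac{486}{\pi(n^2-9)(n^2-81)}&&\text{if }n\equiv\pm1\pmod 6,
\end{aligned}
\end{equation}
and that all other coefficients of $\tau$ and $\omega_0$ vanish.

Indeed, $\chi_0$ has mean zero and jumps by $2\cos2y_r$ at $y_r$. Hence $\spec\chi_0\subset\pm2+6\Z$, which gives the vanishing. The distribution $(\partial^2+36)\tau$ consists of the point masses $6\cos2y_r$ at the points $y_r$; these are the jumps of $\tau'$. Likewise $\omega_0\in C^2$, and $(\partial^2+9)(\partial^2+81)\omega_0$ consists of the jumps of $\omega_0'''$, which are $162(-1)^r\cdot2\cos2y_r=324\cos y_r$. Taking Fourier coefficients gives \eqref{eq:coeff}.

For a trigonometric polynomial $Q$ define
\[
q_j(Q)=\im\Bigl(\wh{s^2Q}(j)\,\ov{\wh{\tau Q}(j)}\Bigr),\qquad
\mu(Q)=\frac{486}{\pi}\bigl(\wh Q(1)+\wh Q(7)\bigr).
\]
Note that $q_j(e^{i\theta}Q)=q_j(Q)$ for real $\theta$. Let
\[
Q_*=e^{iy}+i\eta\,e^{7iy},\qquad
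\kappa=\int\omega_0\,Q_*^2\,\ov{Q_*},\qquad \mu_*=\mu(Q_*).
\]
At $\eta=0$ we have $\kappa=\wh{\omega_0}(-1)\ne0$. Fix $\eta>0$ small enough that $\kappa\ne0$. Clearly $\mu_*\ne0$. The spectrum of $s^2Q_*$ lies in $1+6\Z$, while that of $\tau Q_*$ avoids this class. Therefore
\begin{equation}\label{eq:q0}
q_j(Q_*)=0\qquad\text{for all }j .
\end{equation}

For an integer $J\ge0$, let $\mathcal V$ be the complex span of $Q_*$ and the functions $e^{i(6l+3)y}$, $0\le l\le J$. Put
\[
S=\{-5,1,7,13\}\cup\{6l+3:-1\le l\le J+1\},\qquad S'=S\setminus\{1\}.
\]
Since $s^2=-\frac14(e^{6iy}-2+e^{-6iy})$, we have $\spec(s^2Q)\subset S$ for all $Q\in\mathcal V$.

\begin{lemma}\label{lem:sub}
If $J$ is large enough, the real derivative at $Q_*$ of $q=(q_j)_{j\in S'}:\mathcal V\to\R^{S'}$ is surjective.
\end{lemma}

\begin{proof}
Let $(b_j)_{j\in S}$ be real numbers such that the derivative of $\sum_{j\in S}b_jq_j$ at $Q_*$ vanishes on $\mathcal V$. It suffices to show that all the $b_j$ are equal, because then $b_1=0$ forces $b=0$.

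\emph{Step 1: two recurrences.}
Let $B$ be the Fourier multiplier with symbol $b$ on $S$ and zero elsewhere. Write $\langle u,v\rangle=\int u\ov v$. Then $\sum_jb_jq_j(Q)=\im\langle B(s^2Q),\tau Q\rangle$. The derivative of this expression at $Q_*$ in a direction $P$ is
\[
\im\bigl\langle P,\ s^2B(\tau Q_*)-\tau B(s^2Q_*)\bigr\rangle .
\]
Since $\mathcal V$ is a complex space, $s^2B(\tau Q_*)$ and $\tau B(s^2Q_*)$ have the same Fourier coefficient at $6l+3$ for $0\le l\le J$.

Write $6l+3=6z+1$, where $z=l+\frac13$, and put
\[
b(z)=b_{6z+1},\qquad \beta_\nu=b_{6\nu+1}\quad(-1\le\nu\le2),\qquad H(z)=\frac1{z^2-1}.
\]
By \eqref{eq:coeff}, $\wh\tau(6z)=-H(z)/(4\pi)$, so
\[
\wh{\tau Q_*}(6z+1)=-\frac1{4\pi}\bigl(H(z)+i\eta H(z-1)\bigr).
\]
The coefficients of $-4s^2Q_*$ at $-5,1,7,13$ are $(1,-2,1,0)+i\eta(0,1,-2,1)$. Let $\Delta\psi(z)=\psi(z+1)-2\psi(z)+\psi(z-1)$. The real and imaginary parts of the equality of coefficients give
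\begin{align}
\Delta\bigl[b(z)H(z)\bigr]&=\beta_{-1}H(z+1)-2\beta_0H(z)+\beta_1H(z-1),\label{eq:R1}\\
\Delta\bigl[b(z)H(z-1)\bigr]&=\beta_0H(z)-2\beta_1H(z-1)+\beta_2H(z-2),\label{eq:R2}
\end{align}
for $z=\frac13,\frac43,\dots,J+\frac13$.

\emph{Step 2: choice of $J$.}
Given the six numbers $\beta_{-1},\dots,\beta_2,b(-\frac23),b(\frac13)$, recurrence \eqref{eq:R1} determines $b(z)$ linearly for all $z\in\frac13+\Z$ with $z\ge-\frac23$. The data for which \eqref{eq:R2} also holds for $\frac13\le z\le J+\frac13$ form a subspace of $\R^6$. These subspaces decrease with $J$, so they stabilize. Take $J$ beyond that point. Our solution then extends to a solution of both recurrences for all $z=\frac13,\frac43,\dots$.

\emph{Step 3: such a solution is constant.}
Let $\ell(z)=-\frac12\bigl(\frac1z+\frac1{z+1}\bigr)$, and choose $L$ on $\frac13+\Z$ with $L(z+1)-L(z)=\ell(z)$. Then
\[
\Delta L(z)=\ell(z)-\ell(z-1)=H(z),\qquad L(z)=-\log z+O(1)\quad(z\to+\infty).
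\]
Put $A_1=\beta_{-1}-2\beta_0+\beta_1$ and $A_2=\beta_0-2\beta_1+\beta_2$. Solving \eqref{eq:R1} and \eqref{eq:R2}, we find affine functions $\alpha_1,\alpha_2$ such that
\begin{equation}\label{eq:two}
\begin{aligned}
b(z)&=(z^2-1)\bigl[A_1L(z)+\beta_{-1}\ell(z)-\beta_1\ell(z-1)+\alpha_1(z)\bigr]\\
&=z(z-2)\bigl[A_2L(z-1)+\beta_0\ell(z-1)-\beta_2\ell(z-2)+\alpha_2(z)\bigr].
\end{aligned}
\end{equation}
Consequently $\bigl(A_1(z^2-1)-A_2z(z-2)\bigr)L(z)$ agrees with a rational function at these points $z$. No rational function is asymptotic to $-\log z$, so the polynomial factor is zero. Thus $A_1=A_2=0$.

The two expressions in \eqref{eq:two} are now rational functions that agree at infinitely many points, so they are identical. The first has residue $(\beta_{-1}-\beta_1)/2$ at $z=0$, and the second is regular there. Hence $\beta_{-1}=\beta_1$. Together with $A_1=A_2=0$, this shows that all four $\beta_\nu$ are equal.

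Constant families solve \eqref{eq:R1} and \eqref{eq:R2}. We may therefore subtract the common value from $b$ and from all $\beta_\nu$, and assume $\beta_\nu=0$. Then \eqref{eq:two} reads
\[
b(z)=(z^2-1)\alpha_1(z)=z(z-2)\alpha_2(z).
\]
This is a polynomial of degree at most three with the four zeros $-1,0,1,2$. So $b=0$.
\end{proof}

Fix $J$ as in the lemma. By \eqref{eq:q0} and the implicit function theorem, there are $\rho>0$ and a continuous map $\xi\mapsto Q^\xi$ from $[-\rho,\rho]^{S'}$ to $\mathcal V$ such that
\begin{equation}\label{eq:section}
Q^0=Q_*,\qquad q_j(Q^\xi)=\xi_j\quad(j\in S').
\end{equation}
We decrease $\rho$ so that, for all $\xi,\xi'$ in this cube,
\begin{equation}\label{eq:close}
|\mu(Q^\xi)-\mu_*|\le\frac{|\mu_*|}4,\qquad
\Bigl|\int\omega_0\,(Q^\xi)^2\,\ov{Q^{\xi'}}-\kappa\Bigr|\le\frac{|\kappa|}4 .
\end{equation}
All the objects chosen in this section are now fixed.

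\section{Estimates for finite lacunary sums}\label{sec:est}

Let $N$ be a large multiple of $6$ with $N>2\max_{j\in S}|j|$. Let $K\ge1$ and $|\delta|\le1/N$. For $0\le k\le K$ take $\theta_k\in\R$ and $\xi_k\in[-\rho,\rho]^{S'}$, and put
\[
N_k=2^kN,\qquad a_k=N^{-1}2^{-k/3},\qquad Q_k=e^{i\theta_k}Q^{\xi_k},
\]
\begin{equation}\label{eq:W}
W(y)=\sum_{k=0}^Ka_k\Bigl(Q_k(y)e^{iN_ky}+\ov{Q_k(y)}e^{-iN_ky}\Bigr).
\end{equation}
\emph{In this section all constants, including those in $O(\cdot)$, are independent of $N,K,k,\delta$ and of the parameters $\theta_l,\xi_l$.}

The function $W$ is real and has only odd frequencies. The $Q_k$ lie in a fixed bounded subset of $\mathcal V$, and $a_k=N^{-2/3}N_k^{-1/3}$. Hence
\begin{equation}\label{eq:holder}
\|W\|_\infty\le\frac CN,\qquad
|W(y+h)-W(y)|\le C\sum_ka_k\min(1,N_k|h|)\le C|h|^{1/3}.
\end{equation}
For large $N$ we may therefore define $X,Y,E$ by \eqref{eq:XY}. The positive spectrum of $X$ is contained in the disjoint union of $\{3\}$ and the sets $N_k+S$, $0\le k\le K$. Moreover
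\begin{equation}\label{eq:Xhat}
\wh X(N_k+j)=a_k\,\wh{s^2Q_k}(j)\qquad(j\in S).
\end{equation}

We begin with an exact identity, which is the degree formula in this setting.

\begin{lemma}\label{lem:deg}
We have $\sum_{n\ge1}nE(n)=\delta/4$.
\end{lemma}

\begin{proof}
Since $X$ is a real trigonometric polynomial, Parseval's identity gives $\int X'\chi_\delta Y=-2\sum_{n\ge1}nE(n)$. On $I_r$ we have $Y=(-1)^r\sqrt{1-X^2}$, and $X$ has endpoint values $(-1)^r$ and $(-1)^{r+1}$. Thus
\[
\int_{I_r}X'Y\,dy=-\int_{-1}^1\sqrt{1-x^2}\,dx=-\frac\pi2 .
\]
The values of $\chi_\delta$ on $I_0,\dots,I_5$ add up to $2\delta$. So the mean of $X'\chi_\delta Y$ is $-\delta/2$.
\end{proof}

For $0\le k\le K$ define
\[
\Phi_k=\sum_{l=k}^K2^l\sum_{j\in S}E(N_l+j).
\]

\begin{lemma}\label{lem:est}
For all sufficiently large $N$,
\begin{align}
-a_k^{-2}E(N_k+j)&=\xi_{k,j}+O(N^{-1})&&(0\le k\le K,\ j\in S'),\label{eq:Ea}\\
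N^5\Phi_0&=\sum_{l=0}^K2^{-10l/3}\im\mu(Q_l)+O(N^{-1}),\label{eq:Eb}\\
2^{1/3}N^3\Phi_k&=\im\int\omega_0\,Q_{k-1}^2\ov{Q_k}+O(N^{-1})&&(1\le k\le K).\label{eq:Ec}
\end{align}
\end{lemma}

\begin{proof}
\emph{Preliminaries.}
The function $\Gamma$ and its first four $y$-derivatives are bounded and holomorphic in $w$ for $|w|\le1/4$. By Cauchy's estimates,
\[
\Gamma(y,w)=\sum_{p\ge0}\gamma_p(y)w^p,\qquad\|\gamma_p\|_{C^4}\le C^{p+1}.
\]
Direct expansion gives $\gamma_0=1$, $\gamma_1=-c$ and $\gamma_2=-\frac12$.

Let $\chi$ be a function on $\T$ that is constant on each $I_r$, and let $\psi\in C^4(\T)$. The function $s$ vanishes at the endpoints of each $I_r$. Integrating by parts $b+1$ times on each arc therefore gives
\begin{equation}\label{eq:decay}
\Bigl|\int\chi\,s^b\,\psi\,e^{iny}\Bigr|\le\frac{C\|\chi\|_\infty\|\psi\|_{C^4}}{(1+|n|)^{b+1}}
\qquad(b\in\{1,3\},\ n\in\Z).
\end{equation}

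Let $\mathcal D=\{\pm2^l:0\le l\le K\}$. Put $w_{2^l}=a_lQ_l$ and $w_{-2^l}=a_l\ov{Q_l}$, so that $W=\sum_{n\in\mathcal D}w_ne^{iNny}$. For a tuple $\nu=(\nu_1,\dots,\nu_p)\in\mathcal D^p$ write
\[
m=m(\nu)=\sum_i\nu_i,\qquad w_\nu=\prod_iw_{\nu_i},\qquad \Pi(\nu)=\prod_i|\nu_i|^{-1/3}.
\]
Since $C^4$ is a Banach algebra, $\|w_\nu\|_{C^4}\le(C/N)^p\Pi(\nu)$. Summing geometric series and using $\binom pb\le2^p$, we obtain for $R>0$ and $1\le b\le p$
\begin{equation}\label{eq:count}
\sum_{\nu\in\mathcal D^p}\Pi(\nu)\le C^p,\qquad
\sum_{\substack{\nu\in\mathcal D^p\\ \#\{i:\,|\nu_i|\ge R\}\ge b}}\Pi(\nu)\le C^pR^{-b/3}.
\end{equation}
For large $N$, all the expansions below converge absolutely.

\medskip
\emph{Proof of \eqref{eq:Ea}.}
For $j\in S$,
\[
\wh{\chi_\delta Y}(N_k+j)=\sum_{p\ge0}\sum_{\nu\in\mathcal D^p}
\int\chi_\delta\,s\,\gamma_p\,w_\nu\,e^{-ijy}e^{iN(m-2^k)y}.
\]
By \eqref{eq:decay}, each term is bounded by $C(C/N)^p\Pi(\nu)(1+N|m-2^k|)^{-2}$. The terms with $|m-2^k|\ge2^{k-1}$, which include the term $p=0$, therefore contribute $O(N_k^{-2})=O(a_k/N)$.

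The remaining terms have $2^{k-1}<m<3\cdot2^{k-1}$, so some $|\nu_i|$ is at least $2^{k-1}/p$. By \eqref{eq:count}, those with $p\ge2$ contribute at most
\[
C\sum_{p\ge2}(C/N)^p\,p^{1/3}2^{-k/3}=O(a_k/N).
\]
For $p=1$ only $\nu_1=2^k$ remains. Since $|\delta|\le1/N$, we conclude that
\[
\wh{\chi_\delta Y}(N_k+j)=-a_k\,\wh{\tau Q_k}(j)+O(a_k/N).
\]
Together with \eqref{eq:Xhat} and \eqref{eq:section}, this proves \eqref{eq:Ea}.

\medskip
\emph{An expansion of $\Phi_k$.}
By \eqref{eq:Xhat} and Parseval's identity,
\[
\sum_{j\in S}E(N_l+j)=\im\int\omega_\delta\,\Gamma(\cdot,W)\,a_lQ_le^{iN_ly}.
\]
Hence
\[
\Phi_k=\frac1{2i}\int\omega_\delta\,\Gamma(\cdot,W)\sum_{n\in\mathcal D,\ |n|\ge2^k}n\,w_ne^{iNny}.
\]
Call an entry of $\nu$ \emph{high} if its modulus is at least $2^k$, and \emph{low} otherwise. Let $m_+$ and $m_-$ be the sums of the high and the low entries, so that $m=m_++m_-$. Expanding $\Gamma$ and symmetrizing in the entries gives
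\begin{equation}\label{eq:Phi}
\Phi_k=\frac1{2i}\sum_{p\ge1}\frac1p\sum_{\nu\in\mathcal D^p}m_+\,U(\nu),\qquad
U(\nu)=\int\omega_\delta\,\gamma_{p-1}\,w_\nu\,e^{iNmy}.
\end{equation}
By \eqref{eq:decay},
\begin{equation}\label{eq:U}
|U(\nu)|\le(C/N)^p\,\Pi(\nu)\,(1+N|m|)^{-4}.
\end{equation}

\medskip
\emph{Proof of \eqref{eq:Eb}.}
For $k=0$ we have $m_+=m$. Also $|m|(1+N|m|)^{-4}\le N^{-4}$ for every integer $m$. So the terms of \eqref{eq:Phi} with $p\ge2$ contribute $O(N^{-6})$. The terms with $p=1$ add up to
\[
\sum_{l=0}^K2^la_l\im\int\omega_\delta\,Q_le^{iN_ly}.
\]
By \eqref{eq:decay}, replacing $\omega_\delta$ by $\omega_0$ changes each integral by $O(N^{-1}N_l^{-4})$. Since $6\mid N_l$, formula \eqref{eq:coeff} shows that only the frequencies $1$ and $7$ of $Q_l$ then contribute, and
\[
\int\omega_0\,Q_le^{iN_ly}=N_l^{-4}\bigl(\mu(Q_l)+O(N^{-1})\bigr).
\]
As $2^la_lN_l^{-4}=N^{-5}2^{-10l/3}$, this proves \eqref{eq:Eb}.

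\medskip
\emph{Proof of \eqref{eq:Ec}.}
Let $k\ge1$. Only tuples with $m_+\ne0$ contribute to \eqref{eq:Phi}. For these $|m_+|\ge2^k$, because $m_+$ is a multiple of $2^k$.

If $|m|\ge|m_+|/4$, then $|m_+|(1+N|m|)^{-4}\le4N^{-4}$. By \eqref{eq:U} and \eqref{eq:count}, all such tuples together contribute $O(N^{-5})$.

Let $\mathcal R_p$ be the set of remaining tuples of length $p$. They satisfy
\[
|m_-|>\tfrac34|m_+|\ge\tfrac34\,2^k .
\]
Each low entry has modulus at most $2^{k-1}$, so $|m_+|\le p2^k$. At least two low entries have modulus at least $2^k/(4p)$, since otherwise $|m_-|\le2^{k-1}+2^k/4$. There is also at least one high entry. Thus $p\ge3$, and \eqref{eq:count} with $b=3$ gives
\[
\sum_{\nu\in\mathcal R_p}|m_+|\,\Pi(\nu)\le p2^k\cdot C^p\cdot\frac{4p}{2^k}=4p^2C^p ,
\]
uniformly in $k$. By \eqref{eq:U}, the sets $\mathcal R_p$ with $p\ge4$ contribute $O(N^{-4})$ in total. The tuples in $\mathcal R_3$ with $m\ne0$ contribute $O(N^{-7})$.

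A tuple in $\mathcal R_3$ with $m=0$ has two low entries that cancel one high entry. These tuples are therefore exactly the three permutations of $\nu^*=(2^{k-1},2^{k-1},-2^k)$ and their negatives. Since $U(-\nu^*)=\ov{U(\nu^*)}$ and $\gamma_2=-\frac12$, they contribute
\[
-2^k\im U(\nu^*)=2^{k-1}a_{k-1}^2a_k\im\int\omega_\delta\,Q_{k-1}^2\ov{Q_k}.
\]
Finally, $2^{k-1}a_{k-1}^2a_k=2^{-1/3}N^{-3}$ and $\|\omega_\delta-\omega_0\|_\infty\le1/N$. This proves \eqref{eq:Ec}.
\end{proof}

\section{Proof of Proposition \ref{prop:core}}\label{sec:solve}

\emph{Step 1: choice of $N$ and $\delta_0$.}
Replace the phases $\theta_k$ by the variables
\[
\varphi_0=\theta_0+\arg\mu_*,\qquad
\varphi_k=2\theta_{k-1}-\theta_k+\arg\kappa\quad(1\le k\le K).
\]
This is an invertible affine change of variables. We have $\sum_{l\ge1}2^{-10l/3}<\frac17$. So Lemma \ref{lem:est} and \eqref{eq:close} give
\begin{align*}
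\Bigl|\frac{N^5\Phi_0}{|\mu_*|}-\sin\varphi_0\Bigr|&\le\frac14+\frac17\cdot\frac54+O(N^{-1})=\frac37+O(N^{-1}),\\
\Bigl|\frac{2^{1/3}N^3\Phi_k}{|\kappa|}-\sin\varphi_k\Bigr|&\le\frac14+O(N^{-1})\qquad(1\le k\le K).
\end{align*}
Fix $N$ so large that both right sides are at most $\frac12$, the error in \eqref{eq:Ea} is less than $\rho$, and $\|W\|_\infty\le\frac14$. This choice does not depend on $K$.

Given $\delta,\delta'\in[-\delta_0,\delta_0]$ and $K\ge1$, put
\[
\lambda=\frac{2^K(\delta-\delta')}{4(N_K+1)},\qquad\text{so that}\quad|\lambda|\le\frac{\delta_0}{2N}.
\]
Fix $\delta_0\in(0,1/N]$, independent of $K$, so small that $N^5|\lambda|/|\mu_*|$ and $2^{1/3}N^3|\lambda|/|\kappa|$ are always less than $\frac12$.

\medskip
\emph{Step 2: the finite system.}
Consider the box of parameters
\[
\xi_{k,j}\in[-\rho,\rho],\qquad\varphi_k\in[-\tfrac\pi2,\tfrac\pi2]\qquad(0\le k\le K,\ j\in S').
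\]
On it define the continuous functions
\[
G_{k,j}=-a_k^{-2}E(N_k+j),\qquad
G_0=\frac{N^5(\Phi_0-\lambda)}{|\mu_*|},\qquad
G_k=\frac{2^{1/3}N^3(\Phi_k-\lambda)}{|\kappa|}\quad(k\ge1).
\]
There is one function for each variable. By Step 1, throughout the box,
\[
|G_{k,j}-\xi_{k,j}|<\rho,\qquad|G_k-\sin\varphi_k|<1 .
\]
The Poincar\'e--Miranda theorem gives a common zero. Let $W_K$ be the corresponding function \eqref{eq:W}. For this function,
\[
E(N_k+j)=0\quad(j\in S'),\qquad \Phi_k=\lambda\qquad(0\le k\le K).
\]
It follows that $2^kE(N_k+1)=\Phi_k-\Phi_{k+1}=0$ for $k<K$, and $2^KE(N_K+1)=\lambda$. Also $E$ vanishes outside $\spec X$. So the only positive integers at which $E$ can be nonzero are $3$ and $N_K+1$. Lemma \ref{lem:deg} now gives
\[
3E(3)=\frac\delta4-(N_K+1)2^{-K}\lambda=\frac{\delta'}4 .
\]
Thus $W_K$ satisfies every equation in Proposition \ref{prop:core}, except possibly the one at $n=N_K+1$.

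\medskip
\emph{Step 3: the limit.}
By \eqref{eq:holder}, the functions $W_K$ are bounded in $C^{0,1/3}$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a real $W\in C^{0,1/3}$. The limit satisfies $\|W\|_\infty\le\frac14$ and $W(y+\pi)=-W(y)$. The associated functions $X$ and $Y$ also converge uniformly. Hence \eqref{eq:spec} holds for the limit, and each $E(n)$ converges. Since $N_K+1\to\infty$, the limit satisfies all the equations.

This proves Proposition \ref{prop:core}, and with it Theorems \ref{thm:main} and \ref{thm:single}. \qed

\section{Consequences and optimality}

Write $\nabla_hu=u(\cdot+h)-u$. Let $f=e^{i\phi}$ with $\phi$ continuous on $\R$. Then
\begin{equation}\label{eq:kahane}
\int\nabla_h\phi=h\deg f,\qquad
\int\sin(\nabla_h\phi)=\im\int f(\cdot+h)\ov f=\sum_n|\wh f(n)|^2\sin nh .
\end{equation}
Comparing these two integrals is Kahane's argument \cite{K}.

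\begin{proof}[Proof of Corollary \ref{cor}]
(a) The positive statements are those of \cite{K,B06} recalled in the introduction. The negative ones follow from Theorem \ref{thm:main}. Indeed, $C^{0,1/3}\subset C^{0,\alpha}$ for $\alpha\le1/3$. Also $C^{0,1/3}\subset W^{1/p,p}$ for $p>3$, since $|h|^{p/3-2}$ is then integrable near zero.

(b) If the lower limit is positive, the class contains $C^{0,1/3}(\T;\Sone)$, and Theorem \ref{thm:main} applies. Suppose it is zero. For $f$ in the class and small $h>0$, \eqref{eq:kahane} and $|x-\sin x|\le|x|^3/6$ give
\[
\Bigl|\deg f-\sum_n|\wh f(n)|^2\frac{\sin nh}h\Bigr|\le C_f\frac{\Omega(h)^3}{h}.
\]
The right side tends to zero along a sequence that depends only on $\Omega$.

(c) For the maps in Theorem \ref{thm:main} we have $T_j(f)=T_j(g)$ for all $j$. So for at least one of them the upper limit in \eqref{eq:C} is at least $|d_1-d_0|/2$. This can be made arbitrarily large.

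(d) For $F$ as in Theorem \ref{thm:single} and any summation process,
\[
\Sigma_\varepsilon(F)-\Sigma_\varepsilon(\ov F)=t(\sigma_{n_0,\varepsilon}+\sigma_{-n_0,\varepsilon})\longrightarrow2t .
\]
With $d=0$ and $t=1$, the process therefore fails on $F$ or on $\ov F$. For any $d,t$ and an even process, $\Sigma_\varepsilon(F)=t\sigma_{n_0,\varepsilon}\to t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:opt}]
Write $f=e^{i\phi}$ and $g=e^{i\psi}$ with continuous lifts. For small $h>0$ the real functions $A_h=h^{-1/3}\nabla_h\phi$ and $B_h=h^{-1/3}\nabla_h\psi$ satisfy
\[
\|A_h\|_\infty\le[f]+o(1),\qquad\|B_h\|_\infty\le[g]+o(1).
\]
By \eqref{eq:kahane}, the equality of the moduli, and $\sin x=x-x^3/6+O(|x|^5)$,
\begin{equation}\label{eq:flux}
6(\deg f-\deg g)=\int(A_h^3-B_h^3)+O(h^{2/3}).
\end{equation}
This proves the first assertion.

Put $u=f-g$. For the second assertion it suffices to find $\Lambda>1$ such that $\spec u$ meets $\{R<|n|\le\Lambda R\}$ for all large $R$. Suppose there is no such $\Lambda$. Then for each integer $l\ge2$ there is $R_l\ge l$ with $\wh u(n)=0$ for $R_l<|n|\le l^2R_l$.

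Fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $P_R$ be the Fourier multiplier with symbol $\zeta(n/R)$. It is convolution on $\R$ with a dilate of a Schwartz function of integral one. Hence
\[
\|u-P_Ru\|_\infty\le C[u]R^{-1/3},\qquad\|(P_Ru)'\|_\infty\le C[u]R^{2/3}.
\]
The spectral gap gives $P_{R_l}u=P_{l^2R_l/2}u$. So for $h=h_l=1/(lR_l)$,
\[
\|\nabla_hu\|_\infty\le C[u]\bigl(hR_l^{2/3}+(l^2R_l)^{-1/3}\bigr)=o(h^{1/3}).
\]
We have $\nabla_hf=if\nabla_h\phi+O(h^{2/3})$, and similarly for $g$. It follows that $fA_h-gB_h\to0$ uniformly along $h=h_l$.

Where $f/g$ is not real, this forces $A_h\to0$ and $B_h\to0$. Where $f=g$, it gives $A_h-B_h\to0$. It remains to consider $Z=\{f=-g\}$. If $x$ and $x+h$ both lie in $Z$, then $\nabla_h(\phi-\psi)(x)\in2\pi\Z$, so $A_h(x)=B_h(x)$ when $h$ is small. The measure of $Z\setminus(Z-h)$ tends to zero with $h$.

Thus the uniformly bounded functions $A_h^3-B_h^3$ tend to zero in measure along $h=h_l$. By \eqref{eq:flux}, $\deg f=\deg g$, a contradiction.
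\end{proof}

\end{document}
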